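\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\KL}{\mathrm{KL}}

\title{Polynomial-Time Empirical Bayes Estimation in High-Dimensional\\ Discrete Linear Exponential Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a discrete linear exponential (\texttt{DLE}) family, Robbins' formula expresses the Bayes rule through the marginal mass function. When each unit is a vector of $d$ counts, the available general guarantees are exponential in $d$ or in the number of atoms of the prior. We show that this cost is avoidable in every \texttt{DLE} family with at least three support points. For an arbitrary prior on a fixed parameter box, we estimate the marginal with squared Hellinger error at most $5\P(\imath>\ell)+\epsilon$ using $(de^\ell/\epsilon)^{O(1)}$ observations and operations, where $\imath$ is the information density of one unit. Unlimited computation improves this dependence on the prior only through constants. In particular, mixtures of $k$ product distributions from any such family can be learned in time polynomial in $d$, $k$ and $1/\epsilon$, with no condition on separation or weights. Regret bounds follow under regular and scaled squared error losses. Our estimator is a statistical query algorithm, and no such algorithm has this guarantee in a two-point family. Within that model of computation, the Bernoulli family is therefore the only hard one.
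\end{abstract}

\section{Introduction}

Empirical Bayes methods learn a shrinkage rule from many parallel problems. For counts, the basic tool is the formula of Robbins \cite{R56}, which writes a posterior mean as a ratio of marginal probabilities. Banerjee, Liu, Mukherjee and Sun \cite{BLMS} sought a single scalable implementation of this formula for the whole \texttt{DLE} family, and estimated the ratio by a convex program. Each of their units carries one count. In many applications a unit carries thousands: a cell has one count per gene, and an article has one per platform and time period. The parameters within a unit are dependent, and a good shrinkage rule must learn this dependence.

Two obstacles arise. The first is statistical. The scalar Poisson problem is well understood \cite{PW}, but in dimension $d$ the known regret bounds have the form $(\log n)^{O(d)}/n$ \cite{JPW,JPTW}. They become vacuous before $d$ reaches $\log n$, however simple the prior is. The second obstacle is computational. A prior with $k$ atoms yields a mixture of $k$ product distributions. The general algorithms for such mixtures have exponent $O(k^3)$ in $d$ \cite{FOS}, or $O(k^2)$ for binary data \cite{CM}. Faster ones assume conditioning or separation \cite{JO,GJMRS}.

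We study the model
\begin{equation}\label{model}
p_\theta(y)=\prod_{j=1}^d\frac{a_{y_j}\theta_j^{y_j}}{g(\theta_j)},\qquad
\theta\sim G,\qquad p_G(y)=\int p_\theta(y)\,dG(\theta).
\end{equation}
The coefficients $a_0,a_1,\ldots\ge0$ are known, and $g(x)=\sum_ya_yx^y$. The unknown prior $G$ is any distribution on $\Theta^d$, where $\Theta=[\theta_-,\theta_+]$, $0<\theta_-<\theta_+$, and $\theta_+$ is below the radius of convergence of $g$. We observe independent vectors from $p_G$. Write $H^2(p,q)=\sum(\sqrt p-\sqrt q)^2$, and let $\imath=\log\{p_\theta(Y)/p_G(Y)\}$ be the information density.

This article shows that, if at least three of the $a_y$ are positive, one estimator satisfies
\[
H^2(\hat p,p_G)\le5\,\P_G(\imath>\ell)+\epsilon\qquad\text{for every }G,
\]
with probability $1-\epsilon$, at a cost polynomial in $d$, $e^\ell$ and $1/\epsilon$.

The result has several consequences. First, a prior with $k$ atoms has $\P_G(\imath>\ell)\le ke^{-\ell}$, so arbitrary $k$-component mixtures are learned in fully polynomial time. Second, the prior need not be discrete, and it may contain any amount of mass too complicated to learn. That mass costs only a constant multiple of itself. Third, Robbins' formula converts the bound into regret bounds with no further dependence on $d$. Finally, two lower bounds show that the information term is statistically necessary and that the third support point is necessary for statistical query algorithms.

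The closest earlier work concerns spherical Gaussian mixtures. Quasi-polynomial algorithms were given for finite mixtures in \cite{DK20} and for priors supported on a few small balls in \cite{GKL}. Polynomial time was reached for means in a ball of radius $O(\sqrt{\log k})$ in \cite{DK24}, and recently for arbitrary finite mixtures by Do and Dao \cite{DD}. Location families with slowly decaying Fourier transforms are treated in \cite{KKLZ}. The algorithm of \cite{DD} splits each observation into conditionally independent views. Poisson counts can also be split, as in \cite{BGR}, but this is special. For example, a law on $\{0,1,2\}$ is a sum of two i.i.d.\ variables only if it is binomial. We are not aware of an earlier polynomial-time guarantee for general \texttt{DLE} mixtures.

Our substitute for splitting is overdispersion. Mixing an exponential family spreads it out \cite{S80}, and three support points suffice to measure the spread. We use this to generate exact replicates for a randomly perturbed parameter. Two further ingredients, a screening step and a one-sided fit, keep the complicated part of the prior from corrupting the simple part. We also use known ideas. The subspace recursion is a tensor-train decomposition \cite{O11}, related to the implicit moment methods of \cite{LL,DK24}. Refreshing warm starts from the current fit follows \cite{GKL}. The fit is a boosting procedure in the spirit of \cite{TTV}. The lower bounds adapt standard arguments from \cite{HV} and \cite{BFJKMR,K98}.

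Section \ref{sec:framework} constructs the estimator, and Section \ref{sec:theory} states its properties. Proofs are in the Appendix.

\section{A General Framework for High-Dimensional Estimation in the \texttt{DLE} Family}\label{sec:framework}

Constants $c,C,C_1,\ldots$ and the degrees of all polynomials depend only on $(a_y)$ and $\Theta$. We count operations on real numbers. We allow access to the $a_y$, elementary functions, uniform random numbers, and symmetric eigendecompositions at polynomial cost. The symbol $p_\theta$ also denotes the one-dimensional mass function, and $B(\lambda,R)=\{\theta:\|\theta-\lambda\|^2\le R\}$. Unless stated otherwise, at least three $a_y$ are positive, and $y_0<y_1<y_2$ are the smallest support points.

\subsection{Generalized Robbins' formula for count vectors}

As in \cite{BLMS}, consider the losses $d^{-1}\sum_j\theta_j^{-\kappa}(\delta_j-\theta_j)^2$ for $\kappa\in\{0,1\}$. The Bayes rules are $\E(\theta_j\mid y)$ and $1/\E(\theta_j^{-1}\mid y)$, respectively. If $e_j$ is the $j$th unit vector, then \eqref{model} gives
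\begin{equation}\label{robbins}
\E(\theta_j^{\,l}\mid y)=\frac{a_{y_j}}{a_{y_j+l}}\,\frac{p_G(y+le_j)}{p_G(y)}
\qquad\text{for integers $l\ge-y_j$ with }a_{y_j+l}>0.
\end{equation}
We therefore seek a nonnegative function $\hat p$ that is close to $p_G$ and can be evaluated quickly. It need not be exactly normalized.

\subsection{Replicates from overdispersion}

The estimator has one tuning parameter $L\ge\log d$, always taken larger than a suitable constant. Put $J=\lceil e^L\rceil$. The construction works in the truncated family with coefficients $a_y\one\{y\le J\}$, whose support is denoted by $\Y$. A data vector with a count above $J$ is replaced by $(y_0,\ldots,y_0)$. Lemmas \ref{lem:family}--\ref{lem:fit} refer to the truncated model, with constants uniform in $J$. The truncation is removed in the proof of Theorem \ref{thm:main}.

Let $m(\theta)=\P_\theta(Y>y_0)$, and let $\chi_\lambda$ be the score at $\lambda$ with respect to the parameter $m$. Let $w$ be the probability vector on $\Y$ with $w(y)\propto(1+y)^{-2}$.

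\begin{lemma}\label{lem:family}
There are $\gamma<1$ and $t_0>0$ such that the following hold for all $\theta,\lambda\in\Theta$, with $t=m(\theta)-m(\lambda)$.
\begin{enumerate}
\item[(a)] $p_\theta(y)\le C\gamma^y$ and $|\chi_\lambda(y)|\le C(1+y)$. Each of $t^2$, $H^2(p_\theta,p_\lambda)$ and $\KL(p_\theta\|p_\lambda)$ lies between $c(\theta-\lambda)^2$ and $C(\theta-\lambda)^2$. This also holds without truncation.
\item[(b)] There is an explicit function $\psi_\lambda$ with $|\psi_\lambda|\le C$ and $t^2\le\E_\theta\psi_\lambda\le Ct^2$.
\item[(c)] If $|t|\le t_0$, then $f=p_\theta/p_\lambda$ and $r=f-1-t\chi_\lambda$ satisfy $\E_\lambda f^4\le1+Ct^2$ and $\E_\lambda(r^2/w)\le Ct^4$.
\item[(d)] $\E_\theta\{(p_\lambda w)^{-c}\}\le C$.
\end{enumerate}
\end{lemma}

Part (b) is the only place where the third support point is used. It provides an estimable measure of squared distance from a \emph{reference} $\lambda$.

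Let $I=\{*\}\cup\Y$, and give $\Omega=\{-1,1\}^I$ the uniform measure. For $h\in\mathbb R^I$ with $\|h\|_1\le1/2$, let $Q_h$ be the law on $\Omega$ with density $1+\langle h,u\rangle$.

\begin{lemma}[Replicates]\label{lem:clone}
There is a constant $\alpha>0$ with the following property. For each $\lambda\in\Theta$ there is an efficiently sampled Markov kernel from $\Y$ to $\Omega^4$ that carries every $p_\theta$ to a mixture $\int Q_h^{\otimes4}\,d\pi_{\theta\lambda}(h)$. Under $\pi_{\theta\lambda}$, for $y,y'\in\Y$,
\[
\E h_*=\alpha t,\quad \E h_y=\E h_*h_y=0,\quad
\E h_yh_{y'}=\tfrac18\sigma w(y)\one\{y=y'\},\quad \E\|h\|^2\le Ct^2,
\]
where $t=m(\theta)-m(\lambda)$ and $ct^2\le\sigma\le Ct^2$.
\end{lemma}

Fix a reference $\lambda\in\Theta^d$ and apply these kernels to the coordinates of a data vector. This yields $Z^1,\ldots,Z^4\in\Omega^d$. Their law can be described as follows. Draw $\theta\sim G$ and independent $h_j\sim\pi_{\theta_j\lambda_j}$, and denote the law of $(\theta,h)$ by $\Pi$. Given $(\theta,h)$, the four vectors are i.i.d.\ with law $\bigotimes_jQ_{h_j}$.

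A \emph{noisy copy} of $Z\in\Omega^d$ keeps each $Z_j$ with probability $\beta=1/16$ and otherwise replaces it by a uniform point of $\Omega$, independently over $j$. Given $h$, a noisy copy of a replicate has density
\[
f_h(u)=\prod_{j=1}^d\{1+\beta\langle h_j,u_j\rangle\}.
\]

\subsection{A dictionary for each reference}

Let $V\subset L^2(\Omega)$ be the space with orthonormal basis $\{1\}\cup\{u_i:i\in I\}$. Then $f_h\in V^{\otimes d}$. We look for a small subspace of $V^{\otimes d}$ that nearly contains all mixtures of the $f_h$ coming from parameters near $\lambda$.

\begin{definition}[Screened subspace]\label{def:subspace}
Given an integer $M$, let $N=M\dim V$ and $W_0=\mathbb R$. For $j=1,\ldots,d$, use the first $j$ coordinates as follows.
\begin{enumerate}
\item Let $\phi$ be the vector of functions in the product orthonormal basis of $W_{j-1}\otimes V$, and put $\bar\phi=\phi\,\one\{\|\phi\|^2\le N^{1.05}\}$. Call a pair $(u,u')$ \emph{flagged} if $\langle\bar\phi(u),\bar\phi(u')\rangle>N^{0.9}$.
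\item Generate $\lceil N^{0.2}\rceil$ independent noisy copies of the pair $(Z^1,Z^2)$. Set $\omega=1$ if none is flagged, and $\omega=0$ otherwise. Let $U^3,U^4$ be noisy copies of $Z^3,Z^4$.
\item Estimate $\Sigma_j=\E\{\omega\,\bar\phi(U^3)\bar\phi(U^4)^T\}$ by a symmetric matrix, within $1/N$ in operator norm. Let $W_j\subset W_{j-1}\otimes V$ be spanned by its top $M$ eigenvectors, or by all of them if there are fewer.
\end{enumerate}
\end{definition}

To return to the data space, define $\Gamma_j:V\to L^2(p_{\lambda_j})$ by
\[
\Gamma_j1=1,\qquad \Gamma_ju_*=\frac{\chi_{\lambda_j}}{\alpha\beta},\qquad
\Gamma_ju_y=\frac{\one\{\cdot=y\}-p_{\lambda_j}(y)}{\alpha\beta\sqrt{p_{\lambda_j}(y)}}.
\]
The \emph{degree} of a product basis element of $V^{\otimes d}$ is its number of nonconstant factors. Let $\Gamma^{(D)}$ be the projection onto degrees at most $D$, followed by $\bigotimes_j\Gamma_j$. The \emph{dictionary} $v_\lambda$ is the vector of functions obtained by applying $\Gamma^{(D)}$ to the orthonormal basis of $W_d$.

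The dictionary can be evaluated in polynomial time. Indeed, the basis of $W_d$ is a product of $d$ matrices, and the $j$th is affine in the $j$th argument. Replace each variable $u_i$ in that matrix by $x\,(\Gamma_ju_i)(y_j)$. Multiply the matrices as polynomials in $x$, and add the coefficients of $1,x,\ldots,x^D$.

\subsection{Fitting and choice of references}

We fit $\hat p=sq$, where $q$ is a known positive mass function, by descent on the convex criterion
\[
\mathcal M(s)=\E_qs-\E_p\log s,
\]
where $p$ is the law of the data. The dictionary enters only through squares. Mass that it fails to describe can then only increase the expectations under $p$ that we test.

\begin{definition}[One-sided fit]\label{def:fit}
The inputs are $q$, a vector function $v$, and numbers $K\ge1$, $\epsilon_0\in(0,1/10)$ and $B\ge\max(1,\E_q\|v\|^2)$. Put $T=3BK^2/\epsilon_0^2$ and $\tau=\epsilon_0^3/(3T)$, and start from $s\equiv1$. For the current $s$, let $\cS=\{s\le T,\ \|v\|^2\le T\}$ and consider the directions
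\[
u=-\one\{s>2\epsilon_0\}\qquad\text{and}\qquad
u=\frac{\epsilon_0^2}{T}\,\frac{(z^Tv)^2}{s^2}\,\one_\cS,\quad\|z\|\le1.
\]
Estimate their gains $\E_pu-\E_q(su)$ uniformly within $\tau$. The best $z$ is found by an eigendecomposition. If some estimated gain is at least $2\tau$, replace $s$ by $s\exp\{\tau u/(4T)\}$ and repeat. Otherwise stop.
\end{definition}

\begin{definition}[The estimator]\label{def:estimator}
Let $\Lambda_1=\{\theta_-\}$. For $i=1,\ldots,d$, use the first $i$ coordinates as follows.
\begin{enumerate}
\item Compute $v_\lambda$ for each $\lambda\in\Lambda_i$. Put $q=|\Lambda_i|^{-1}\sum_\lambda p_\lambda$, and let $v$ be a scalar multiple of the concatenation of the vectors $v_\lambda p_\lambda/q$.
\item Run the one-sided fit with $\epsilon_0=e^{-2L}$. If $i=d$, return $\hat p=sq$, extended by zero outside $\Y^d$.
\item Otherwise, draw $\lceil e^{C_1L}\rceil$ points $X$ from the mass function $\bar p\propto sq$. For each point and each $j\le i$, estimate $m_j(X)=\bar p(Y_j>y_0\mid Y_{<j}=X_{<j})$ within $1/d$. Project the estimate onto $m(\Theta)$ and invert $m$ within $1/d$, obtaining $\lambda_j\in\Theta$. Put $(\lambda_1,\ldots,\lambda_i,\theta_-)$ in $\Lambda_{i+1}$.
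\end{enumerate}
The remaining parameters are functions of $L$, fixed in the proofs.
\end{definition}

Every step uses the data only to estimate expectations of polynomially bounded functions to inverse polynomial accuracy. The procedure is thus a statistical query algorithm \cite{K98}. We use fresh observations or simulations for each estimate. By Hoeffding's inequality, all estimates are accurate with probability at least $1-e^{-2L}$, at polynomial cost. The lemmas below are stated on this event.

\section{Theory}\label{sec:theory}

We first study the dictionary, then the estimate of the marginal, and then the empirical Bayes rule. The section ends with the lower bounds.

\subsection{Theoretical properties of the dictionary}

Fix $\lambda\in\Theta^d$, $R\ge L$ and $\eta\in(0,1)$. The next two lemmas make no assumption on $G$ outside $B(\lambda,R)$.

\begin{lemma}\label{lem:subspace}
For some $M$ polynomial in $e^R/\eta$, every function $b(\theta,h)$ vanishing for $\theta\notin B(\lambda,R)$ satisfies
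\[
\operatorname{dist}\Big(\int bf_h\,d\Pi,\ W_d\Big)^2\le\eta^2\int b^2\|f_h\|_2^2\,d\Pi,
\]
whenever the right side is finite.
\end{lemma}

\begin{lemma}\label{lem:dictionary}
For $\theta\in B(\lambda,R)$ there are functions $F_{\theta\lambda}$, not depending on $\eta$, with
\[
0\le F_{\theta\lambda}\le p_\theta/p_\lambda,\qquad
\E_\lambda F_{\theta\lambda}\ge1-e^{-R},\qquad
\|F_{\theta\lambda}\|_{L^4(p_\lambda)}\le e^{CR}.
\]
One can choose $M$ and $D$ so that the cost of $v_\lambda$ and the value of $\E_\lambda\|v_\lambda\|^2$ are polynomial in $e^R/\eta$, and so that for every Borel set $A\subset B(\lambda,R)$,
\[
\Big\|\int_AF_{\theta\lambda}\,dG(\theta)-z^Tv_\lambda\Big\|_{L^2(p_\lambda)}\le\eta
\quad\text{for some $z$ with }\|z\|\le e^{CR}.
\]
\end{lemma}

\subsection{Theoretical properties of $\hat p$}

In the setting of Definition \ref{def:fit}, call a function $F$ \emph{represented} if $0\le Fq\le p$, $\|F\|_{L^4(q)}\le K$, and $\|F-z^Tv\|_{L^2(q)}\le\epsilon_0^3/K^2$ for some $\|z\|\le1$.

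\begin{lemma}\label{lem:fit}
The fit stops after a number of steps polynomial in $T$, with $\epsilon_0\le s\le2T$ and $\E_qs\le1+3\epsilon_0$. Every represented $F$ satisfies
\begin{align}
H^2(sq,p)&\le4(1-\E_qF)+18\epsilon_0,\label{fit1}\\
\E_q\big[F\one\{F\le2s\}\big]&\ge\tfrac89\E_qF-3\epsilon_0.\label{fit2}
\end{align}
\end{lemma}

Inequality \eqref{fit1} gives the final accuracy. Inequality \eqref{fit2} says that the fit covers each represented part of the data, even a small one. This allows the references to be refreshed without any accumulation of error.

Call $\theta$ \emph{light} if $G(B(\theta,L))<e^{-L}$, and let $\Delta_L(G)$ be the prior mass of the light points.

\begin{theorem}\label{thm:main}
Suppose that at least three $a_y$ are positive, and let $G$ be any prior on $\Theta^d$.
\begin{enumerate}
\item[(a)] The estimator uses at most $e^{CL}$ observations and operations, and $\hat p(y)$ can be evaluated in $e^{CL}$ operations. With probability at least $1-e^{-L}$,
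\[
H^2(\hat p,p_G)\le5\Delta_L(G)+Ce^{-L}.
\]
\item[(b)] Given $\ell\ge0$ and $\epsilon\in(0,1/2)$, there is a choice of $L$, not depending on $G$, for which these costs are at most $(de^\ell/\epsilon)^C$ and, with probability at least $1-\epsilon$,
\[
H^2(\hat p,p_G)\le5\,\P_G(\imath>\ell)+\epsilon.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Suppose that $G$ is supported on $k$ Euclidean balls of radius $\sqrt R$. Then $\Delta_L(G)\le ke^{-L}$ for $L\ge4R$, so error $\epsilon$ costs $(dke^R/\epsilon)^C$. The case $R=0$ covers all mixtures with $k$ components. More generally, $\P_G(\imath>\ell)\le\{I(\theta;Y)+1\}/\ell$. Hence the error from $n$ observations tends to zero, in time polynomial in $n$, whenever $I(\theta;Y)+\log d=o(\log n)$.
\end{remark}

\subsection{Properties of the empirical Bayes rule}

Assume now that all $a_y$ are positive, and fix an integer $J_0\ge1$. For $\kappa=0$, substitute $\hat p$ into \eqref{robbins} with $l=1$ and clip the result to $\Theta$.

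For $\kappa=1$, estimate $\E(\theta_j^{-1}\mid y)$, clip it to $[\theta_+^{-1},\theta_-^{-1}]$, and take the reciprocal. When $y_j\ge1$, use \eqref{robbins} with $l=-1$. When $y_j=0$, first replace $1/\theta_j$ by the polynomial $\theta_+^{-1}\sum_{l=0}^{J_0}(1-\theta_j/\theta_+)^l$, and then apply \eqref{robbins} to its monomials. For either loss, use any value in $\Theta$ if $\hat p(y)=0$.

Let $\mathrm{Reg}_\kappa(G)$ be the expected loss of this rule on a new unit, minus the Bayes risk.

\begin{theorem}\label{thm:regret}
Use $\hat p$ from Theorem \ref{thm:main}(b), and put $\Delta=\P_G(\imath>\ell)+\epsilon$. Then
\[
\mathrm{Reg}_0(G)\le C\Big(1+\max_{y\le J_0}\frac{a_y}{a_{y+1}}\Big)\Delta+Ce^{-cJ_0},
\qquad
\mathrm{Reg}_1(G)\le C(J_0)\sqrt\Delta+Ce^{-cJ_0},
\]
where $C(J_0)$ does not depend on $d$ or $G$. If $a_y/a_{y+1}$ grows at most polynomially, then $\mathrm{Reg}_0(G)\le C\Delta\log^C(2+1/\Delta)$.
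\end{theorem}

The growth condition holds for the Poisson, negative binomial and Conway--Maxwell--Poisson families. Under it, for a prior with $k$ atoms, even the squared error regret summed over all $d$ coordinates is at most $\epsilon$ at cost $(dk/\epsilon)^C$. If some $a_y$ vanish, the same proof controls the regret at the counts where \eqref{robbins} applies.

\begin{remark}[Compound estimation]
Suppose that the $n$ units have fixed parameters, with empirical distribution $G_n$. Train on $n_0$ units drawn with replacement, where $n_0$ is the sample size in Theorem \ref{thm:main}, and apply the rule to all units. The training indices and a uniformly chosen test index are distinct with probability at least $1-(n_0+1)^2/n$. On this event the experiment can be coupled with \eqref{model} under $G_n$. Since the losses are bounded, the compound regret against the best separable rule is at most $\mathrm{Reg}_\kappa(G_n)+Cn_0^2/n$.
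\end{remark}

\subsection{Lower bounds}

The first bound applies at every prior and allows unlimited computation.

\begin{theorem}\label{thm:stat}
Let $\tilde p$ be any estimator of the mass function from $n$ observations, and write $\mathcal R(G)=\E_GH^2(\tilde p,p_G)$. For any $G$, let $G'$ be the empirical distribution of $n^3$ independent draws from $G$. Then
\[
\mathcal R(G)+\E\,\mathcal R(G')\ge\tfrac14\P_G(\imath>4\log n)-\tfrac1n.
\]
\end{theorem}

For comparison, normalizing $\hat p$ at most doubles its Hellinger error. Also $\E\,\P_{G'}(\imath>2\ell)\le\P_G(\imath>\ell)+e^{-\ell}$, because $p_{G'}\{p_G>e^\ell p_{G'}\}\le e^{-\ell}$. For $n\ge(2d)^C$, Theorem \ref{thm:main} therefore bounds the same sum of risks by $C\P_G(\imath>c\log n)+Cn^{-c}$, in polynomial time.

A statistical query algorithm with tolerance $\tau$ sees the data only through values of $\E_{p_G}\varphi$, for adaptively chosen $|\varphi|\le1$, each with an adversarial error of at most $\tau$. The next theorem is the familiar parity obstruction (see \cite{CM}), stated for an arbitrary interval $\Theta$.

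\begin{theorem}\label{thm:sq}
Suppose that exactly two $a_y$ are positive, and let $1\le r\le d$. Consider a statistical query algorithm with tolerance $\tau$ that attains $H^2(\hat p,p_G)<c^r$ with probability at least $2/3$ for every uniform prior on at most $2^r$ points. It must make at least $\frac13\tau^2\binom dr$ queries.
\end{theorem}

These priors have $\imath\le r\log2$. Taking $r$ to be a large constant rules out any bound $(de^\ell/\epsilon)^C$ on both the number of queries and $1/\tau$. Thus \emph{a nondegenerate \texttt{DLE} family admits a polynomial statistical query algorithm with the guarantee of Theorem \ref{thm:main}(b) if and only if it has at least three support points.}

\begin{remark}
Our exponents are large, so Theorem \ref{thm:main} settles a question of tractability and does not yet give a practical procedure. The proof also uses $\theta_->0$. It does not cover parameters that approach zero as $d$ grows.
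\end{remark}

\appendix
\section{Technical Details and Proofs}

We use the following reverse hypercontractive inequality.

\medskip\noindent\textbf{Lemma A} (Mossel, Oleszkiewicz and Sen \cite{MOS}). \emph{On a finite product probability space, let $T_\rho$ be the tensor product of the operators $\rho\,\mathrm{Id}+(1-\rho)\E$. If $q<p<1$ and $0\le\rho\le(1-p)/(1-q)$, then $\|T_\rho f\|_q\ge\|f\|_p$ for all positive $f$.}

\medskip\noindent It extends to nonnegative $f$ by taking limits.

\subsection{Proof of Lemma \ref{lem:family}}

(a) We have $a_y\theta_+^y\le C\gamma^y$ for some $\gamma<1$. For every $J\ge y_2$, including $J=\infty$, the normalizer lies between two positive constants. Hence $p_\theta(y)\le C\gamma^y$. As functions of $\log\theta$, both $m$ and the log normalizer have bounded first and second derivatives, and
\[
m'=p_\theta(y_0)(\E_\theta Y-y_0)\ge p_\theta(y_0)p_\theta(y_1)\ge c.
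\]
Thus $\chi_\lambda(y)=(y-\E_\lambda Y)/m'$ obeys the stated bound, and
\[
c(\theta-\lambda)^2\le t^2\le H^2(p_\theta,p_\lambda)\le\KL(p_\theta\|p_\lambda)\le C(\theta-\lambda)^2.
\]

(b) Put $k_1=y_1-y_0$, $k_2=y_2-y_1$ and $x=\log(\theta/\lambda)$. The bounded function
\[
\frac{k_2\one\{y=y_0\}-(k_1+k_2)\one\{y=y_1\}+k_1\one\{y=y_2\}}{p_\lambda(y)}
\]
has expectation $\{p_\theta(y_1)/p_\lambda(y_1)\}(k_2e^{-k_1x}+k_1e^{k_2x}-k_1-k_2)$ under $p_\theta$. The last factor and its derivative vanish at $x=0$, and its second derivative is positive. The expectation is therefore comparable to $x^2$, and hence to $t^2$. Take $\psi_\lambda$ to be a constant multiple of this function.

(c) Taylor's theorem in the parameter $m$ gives $|r(y)|\le Ct^2(1+y)^2e^{Ct_0y}$. Choose $t_0$ so that $\gamma e^{4Ct_0}<1$. Since $1/w(y)\le C(1+y)^2$, we obtain $\E_\lambda(r^2/w)\le Ct^4$ and $\E_\lambda(f-1)^4\le Ct^4$. Expanding $f^4$ and using $\E_\lambda(f-1)=0$ gives the other claim.

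(d) We have $p_\lambda(y)\ge C^{-1}(\theta_-/\theta_+)^yp_\theta(y)$. The expectation is thus at most
\[
C\sum_y\gamma^{(1-c)y}(\theta_+/\theta_-)^{cy}(1+y)^{2c},
\]
which is finite for small $c$. \qed

\subsection{Proof of Lemma \ref{lem:clone}}

Let $\mathcal Z=\{0,\pm\frac14,\pm\frac12\}$. Let $\nu$ put mass $1/10$ at each $ze_*$, $z\in\mathcal Z$, and mass $w(y)/4$ at each of $\pm e_y/2$, $y\in\Y$. For $\mathbf u=(u^1,\ldots,u^4)\in\Omega^4$, put $P_{\mathbf u}(h)=\prod_{i=1}^4(1+\langle h,u^i\rangle)$. Given the count $y$, the kernel has density
\[
1+\alpha\{\one(y>y_0)-m(\lambda)\}\sum_{i=1}^4u^i_*
+C_2\alpha^2\psi_\lambda(y)\Big(\int P_{\mathbf u}\,d\nu-1\Big).
\]
We choose $C_2$ below, and then take $\alpha\le1/4$ small enough that this density lies in $[1/2,3/2]$ and $\sigma:=C_2\alpha^2\E_\theta\psi_\lambda\le1/2$. The density integrates to one, and it can be sampled by rejection from the uniform law.

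Put $x=\alpha t/(1-\sigma)$ and $P(z)=P_{\mathbf u}(ze_*)$. Averaging the kernel over $p_\theta$ gives the density
\begin{equation}\label{avg}
(1-\sigma)\{P(0)+xP'(0)\}+\sigma\int P_{\mathbf u}\,d\nu.
\end{equation}
Let $l_z$ be the Lagrange basis polynomials for the nodes $\mathcal Z$, and put $b_z=l_z(x)-l_z(0)-xl_z'(0)$. Every polynomial $P$ of degree at most four satisfies
\begin{equation}\label{lagrange}
P(0)+xP'(0)=P(x)-\sum_{z\in\mathcal Z}b_zP(z).
\end{equation}
Each $|b_z|$ is at most an absolute constant times $\alpha^2t^2$. So $|b_z|\le\sigma/10$ if $C_2$ is large. Consequently
\[
\pi_{\theta\lambda}=(1-\sigma)\Big(\delta_{xe_*}-\sum_zb_z\delta_{ze_*}\Big)+\sigma\nu
\]
is nonnegative, and \eqref{avg} equals $\int P_{\mathbf u}\,d\pi_{\theta\lambda}$. Applying \eqref{lagrange} to $1$, $z$ and $z^2$ shows that this measure has total mass one, $\E h_*=\alpha t$ and $\E h_*^2\le\sigma$. The moments involving $h_y$ come only from $\sigma\nu$, and are as stated. \qed

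\subsection{Proof of Lemma \ref{lem:subspace}}

Fix a step $j$. Given $h$, let $\mu(h)$ and $\bar\mu(h)$ be the means of $\phi(U)$ and $\bar\phi(U)$ for $U\sim f_h$. Let $\rho(h)$ be the probability that two independent draws from $f_h$ are flagged, and let $\omega(h)=\E(\omega\mid h)$. Conditional independence of the replicates gives
\[
\Sigma_j=\int\omega(h)\,\bar\mu(h)\bar\mu(h)^T\,d\Pi.
\]

\emph{Step 1: screening bounds the trace, for every prior.} On one coordinate, the noise kernel is at least $1-\beta$ times the uniform law. Its output law $Q_{\beta h_i}$ is at most $1+\beta/2$ times the uniform law. Since $(1-\beta)/(1+\beta/2)\ge7/8$, the noise kernel equals $\frac78Q_{\beta h_i}+\frac18\mathsf K_i$, where $\mathsf K_i$ is a Markov kernel carrying $Q_{h_i}$ to $Q_{\beta h_i}$.

Let $\Psi$ be the probability, given $(Z^1,Z^2)$, that a noisy copy of this pair is flagged. Tensorizing the decomposition gives $\Psi=T_{1/8}\varphi$ on the product space of $(Z^1,Z^2)$ given $h$. Here $\varphi$ is the image of the flag indicator under the kernels $\mathsf K_i$, so $0\le\varphi\le1$ and $\E\varphi=\rho(h)$. Lemma A with $q=-1$ and $p=3/4$ yields
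\[
(\E\Psi^{-1})^{-1}\ge\|\varphi\|_{3/4}\ge\rho(h)^{4/3}.
\]
With $N'=\lceil N^{0.2}\rceil$, it follows that $\omega(h)=\E(1-\Psi)^{N'}\le1/\{N'\rho(h)^{4/3}\}$. Hence $\omega\rho\le\omega^{3/4}\rho\le N^{-0.15}$. Also $\|\bar\mu(h)\|^2\le N^{0.9}+N^{1.05}\rho(h)$. Therefore
\[
\operatorname{tr}\Sigma_j\le2N^{0.9}.
\]
Since $\Sigma_j$ is positive semidefinite, Weyl's inequality shows that each unit vector $a$ in the discarded space $(W_{j-1}\otimes V)\ominus W_j$ satisfies
\begin{equation}\label{discard}
a^T\Sigma_ja\le2N^{0.9}/M+2/N\le4(\dim V)N^{-0.1}.
\end{equation}

\emph{Step 2: nearby parameters pass the screen.} Write $K_h=\|f_h\|_4\ge1$. It also bounds the $L^4$ norm of every partial product in $f_h$. We have $K_h^4\le\prod_i(1+C\|h_i\|^2)$, so Lemma \ref{lem:clone} gives $\E(K_h^4\mid\theta)\le e^{CR}$ on $B(\lambda,R)$.

Under the uniform measure, $\E\|\phi\|^2\le N$ and $\E\langle\phi(U),\phi(U')\rangle^2\le N$. Thus clipping has uniform probability at most $N^{-0.05}$, and flagging has uniform probability at most $N^{-0.8}$. By H\"older's inequality,
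\[
|a^T\bar\mu|\le K_h,\qquad |a^T(\mu-\bar\mu)|\le K_hN^{-1/80},\qquad
1-\omega(h)\le N'\rho(h)\le2K_h^2N^{-0.2}.
\]
These imply $(a^T\mu)^2\le2\omega(h)(a^T\bar\mu)^2+6K_h^4N^{-1/40}$. With \eqref{discard}, we get
\begin{equation}\label{local}
\int_{\theta\in B(\lambda,R)}(a^T\mu)^2\,d\Pi\le\zeta:=8(\dim V)N^{-0.1}+6e^{CR}N^{-1/40}.
\end{equation}

\emph{Step 3: the errors add.} Let $P_j$ project onto the space discarded at step $j$. The projections $P_j\otimes\mathrm{Id}$ on $V^{\otimes d}$ are mutually orthogonal, and their sum projects onto $W_d^\perp$. Factor $f_h=f_{\le j}\otimes f_{>j}$, and let $(\varphi_l)$ be an orthonormal basis of $V^{\otimes(d-j)}$. By \eqref{local} and the Cauchy--Schwarz inequality,
\[
\Big\|(P_j\otimes\mathrm{Id})\int bf_h\,d\Pi\Big\|^2
=\sum_l\Big\|\int b\langle f_{>j},\varphi_l\rangle P_jf_{\le j}\,d\Pi\Big\|^2
\le\zeta\int b^2\|f_{>j}\|_2^2\,d\Pi.
\]
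Sum over $j$ and use $\|f_{>j}\|_2\le\|f_h\|_2$. Since $d$ and $\dim V$ are at most $Ce^R$, a polynomial choice of $M$ gives $d\zeta\le\eta^2$. \qed

\subsection{Proof of Lemma \ref{lem:dictionary}}

\emph{Step 1: truncating the likelihood ratio.} Fix $\theta\in B(\lambda,R)$. Put $t_j=m(\theta_j)-m(\lambda_j)$ and $S=\{j:|t_j|>t_0\}$. Then $\sum_jt_j^2\le CR$ and $|S|\le CR$. Call $x_S\in\Y^S$ \emph{ordinary} if
\[
\prod_{j\in S}p_{\lambda_j}(x_j)w(x_j)\ge e^{-C_3R}.
\]
By Lemma \ref{lem:family}(d) and Markov's inequality, $Y_S$ is ordinary with $p_\theta$-probability at least $1-e^{-R}$ if $C_3$ is large. Define $F_{\theta\lambda}(y)=\{p_\theta(y)/p_\lambda(y)\}\one\{y_S\text{ is ordinary}\}$.

This function is a sum over ordinary $x_S$, with weights $p_\theta(x_S)$, of the products $f=\prod_jf_j$ given by
\[
f_j=p_{\theta_j}/p_{\lambda_j}\quad(j\notin S),\qquad
f_j=\one\{\cdot=x_j\}/p_{\lambda_j}(x_j)\quad(j\in S).
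\]
Each product has $\E_\lambda f^4\le e^{CR}$, by Lemma \ref{lem:family}(c) and the definition of ordinary. This proves the first assertions.

\emph{Step 2: recovering each product from the replicates.} Let $r_j=f_j-1-t_j\chi_{\lambda_j}$, which has mean zero under $p_{\lambda_j}$. With $\sigma_j$ from Lemma \ref{lem:clone}, define
\[
b_j(h_j)=1+\frac{8\alpha}{\sigma_j}\sum_{y\in\Y}\frac{r_j(y)\sqrt{p_{\lambda_j}(y)}}{w(y)}\,h_{j,y},
\]
and set $b_j=1$ if $t_j=0$. Put $b=\prod_jb_j$. The moments in Lemma \ref{lem:clone} give
\[
\xi:=\E(bf_h\mid\theta)=\bigotimes_j\Big\{1+\alpha\beta\Big(t_ju_*+\sum_yr_j(y)\sqrt{p_{\lambda_j}(y)}\,u_y\Big)\Big\}.
\]
Hence $(\bigotimes_j\Gamma_j)\xi=f$.

The same moments give $\E(b_j-1)^2=8\alpha^2\E_{\lambda_j}(r_j^2/w)/\sigma_j$. This is at most $Ct_j^2$ for $j\notin S$, and at most $C/\{p_{\lambda_j}(x_j)w(x_j)\}$ for $j\in S$. Moreover,
\[
\E\{b_j^2(1+\beta^2\|h_j\|^2)\}\le1+Ct_j^2+2\E(b_j-1)^2.
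\]
Taking the product over $j$ yields
\begin{equation}\label{weight}
\E(b^2\|f_h\|_2^2\mid\theta)\le e^{CR}.
\end{equation}

\emph{Step 3: truncating the degree.} Each $\Gamma_j$ maps centered functions to centered functions, with norm at most some $C_4\ge1$. Thus $\bigotimes_j\Gamma_j$ respects the orthogonal decompositions indexed by the set of centered factors. In particular $\|\Gamma^{(D)}\|\le C_4^D$, and
\[
\|f-\Gamma^{(D)}\xi\|_2^2\le2^{-D}\prod_j(1+2\operatorname{Var}_{\lambda_j}f_j)\le2^{-D}\|f\|_2^4\le2^{-D}e^{CR}.
\]
Choose $D=\lceil C\{R+\log(1/\eta)\}\rceil$ so that this is at most $\eta^2/4$.

Now sum $b$ over ordinary $x_S$ with weights $p_\theta(x_S)$, multiply by $\one_A(\theta)$, and call the result $\bar b$. Let $\bar\xi=\int\bar bf_h\,d\Pi$. By Jensen's inequality and \eqref{weight},
\[
\|\bar\xi\|^2\le\int\bar b^2\|f_h\|_2^2\,d\Pi\le e^{CR}.
\]
Also, $\Gamma^{(D)}\bar\xi$ is within $\eta/2$ of $\int_AF_{\theta\lambda}\,dG$. Apply Lemma \ref{lem:subspace} with accuracy $\eta C_4^{-D}e^{-CR}/2$, and let $z$ be the coordinate vector of the projection of $\bar\xi$ onto $W_d$. This gives the required approximation. Finally, $\E_\lambda\|v_\lambda\|^2\le MC_4^{2D}$ is polynomial in $e^R/\eta$. \qed

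\subsection{Proof of Lemma \ref{lem:fit}}

While $s\ge\epsilon_0$, all directions satisfy $|u|\le1$, and an update changes $s$ by a factor between $1/2$ and $2$. It decreases $s$ only where $s>2\epsilon_0$, and increases it only where $s\le T$. So $\epsilon_0\le s\le2T$ throughout.

An accepted direction has true gain at least $\tau$. Since $e^x\le1+x+x^2$ for $|x|\le1$, the update lowers $\mathcal M$ by at least $\tau^2/(8T)$. The criterion starts at $1$ and is at least $-\log(2T)$. This bounds the number of steps.

At termination all true gains are at most $3\tau$. The first direction gives $\E_qs\le1+3\epsilon_0$. The others give
\begin{equation}\label{stop}
\E_p\{\one_\cS(z^Tv)^2/s^2\}\le\E_q\{\one_\cS(z^Tv)^2/s\}+\epsilon_0\qquad(\|z\|\le1).
\end{equation}

Let $F$ be represented, with coefficient vector $z$ and error $e=z^Tv-F$. By Markov's inequality $q(\cS^c)\le3B/T$, so $\E_q(F\one_{\cS^c})\le\epsilon_0$. On the left of \eqref{stop}, use $p\ge Fq$ and then $(z^Tv)^2\ge F^2-2F|e|$. On the right, expand the square. This gives
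\begin{equation}\label{cubic}
\E_q\Big\{\one_\cS\Big(\frac{F^3}{s^2}-\frac{F^2}{s}\Big)\Big\}
\le\epsilon_0+\frac{2K^2\|e\|_2}{\epsilon_0^2}+\frac{2K\|e\|_2+\|e\|_2^2}{\epsilon_0}\le4\epsilon_0.
\end{equation}

On $\cS$ we use
\[
(\sqrt F-\sqrt s)^2\le\frac{(F-s)^2(F+s)}{s^2}=\frac{F^3}{s^2}-\frac{F^2}{s}+s-F,
\]
and on $\cS^c$ we use $(\sqrt F-\sqrt s)^2\le(s-F)+2F$. Hence $H^2(sq,Fq)\le1-\E_qF+9\epsilon_0$. Since $Fq\le p$, we also have $H^2(Fq,p)\le1-\E_qF$. The triangle inequality proves \eqref{fit1}.

Finally, $F^3/s^2-F^2/s$ is at least $-F/4$ everywhere and at least $2F$ where $F>2s$. So \eqref{cubic} gives
\[
\tfrac94\E_q[F\one_\cS\one\{F>2s\}]\le\tfrac14\E_qF+4\epsilon_0.
\]
Together with $\E_q(F\one_{\cS^c})\le\epsilon_0$, this proves \eqref{fit2}. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Choose a maximal set of points $\theta^1,\ldots,\theta^k$ that are not light and whose mutual distances exceed $2\sqrt L$. The balls $B(\theta^a,L)$ are disjoint and have mass at least $e^{-L}$, so $k\le e^L$. The balls $B(\theta^a,4L)$ cover all points that are not light.

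At stage $i$, all parameters, balls and distributions refer to the first $i$ coordinates. Passing to these coordinates cannot decrease the mass of a ball. We prove by induction that
\begin{equation}\label{invariant}
\text{for each $a$ there is $\lambda\in\Lambda_i$ with }\|\lambda-\theta^a\|^2\le C_5L.
\end{equation}
This holds for $i=1$, since $\Theta$ is bounded.

\emph{Step 1: represented functions.} Assume \eqref{invariant}, and put $R=(2+\sqrt{C_5})^2L$. Any Borel set $A\subset\bigcup_aB(\theta^a,4L)$ can be partitioned into sets $A_\lambda\subset B(\lambda,R)$, $\lambda\in\Lambda_i$. Define
\[
F_A=\sum_{\lambda\in\Lambda_i}\frac{p_\lambda}{q}\int_{A_\lambda}F_{\theta\lambda}\,dG(\theta).
\]
Then $F_Aq\le\int_Ap_\theta\,dG$ and $\E_qF_A\ge(1-e^{-L})G(A)$.

Since $p_\lambda/q\le|\Lambda_i|$, multiplication by $p_\lambda/q$ has norm at most $|\Lambda_i|$ from $L^r(p_\lambda)$ to $L^r(q)$, for $r\ge1$. Thus $\|F_A\|_{L^4(q)}\le K:=|\Lambda_i|e^{CR}$. Use Lemma \ref{lem:dictionary} with $\eta=\epsilon_0^3/(K|\Lambda_i|)^2$, and take the scalar multiple in Definition \ref{def:estimator} to be $K$. Every $F_A$ is then represented. We may take $B=e^{CL}$, so the dictionaries and the fit cost $e^{CL}$.

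\emph{Step 2: the fit overlaps each center.} Fix $a$. Put $A=B(\theta^a,L)$ and $p_A=G(A)^{-1}\int_Ap_\theta\,dG$. By \eqref{fit2}, the measure
\[
\nu_A=F_Aq\,\one\{F_A\le2s\}/G(A)
\]
has mass at least $3/4$. It satisfies $\nu_A\le p_A$ and $\bar p\ge e^{-L}\nu_A/4$.

By convexity and Lemma \ref{lem:family}(a), $\KL(p_A\|p_{\theta^a})\le CL$. The positive part of a log likelihood ratio has mean at most $\KL+1$. So Markov's inequality gives $p_A\{p_A>e^{CL}p_{\theta^a}\}\le1/4$, after increasing $C$. The complementary set has $\nu_A$-mass at least $1/2$, and $p_{\theta^a}\ge e^{-CL}\nu_A$ there. Therefore
\begin{equation}\label{affinity}
\sum_x\sqrt{\bar p(x)p_{\theta^a}(x)}\ge e^{-C_6L}.
\end{equation}
The constant $C_6$ comes only from Lemma \ref{lem:family}(a). In particular, it depends on neither $C_1$ nor $C_5$.

\emph{Step 3: new references.} Put $\mathcal D(x)=\sum_{j\le i}\{m_j(x)-m(\theta^a_j)\}^2$. The Hellinger affinity between $\bar p(\cdot\mid x_{<j})$ and $p_{\theta^a_j}$ is at most $\exp[-\{m_j(x)-m(\theta^a_j)\}^2/2]$. Summing over $x_i,\ldots,x_1$ in turn gives
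\[
\sum_x\sqrt{\bar p(x)p_{\theta^a}(x)}\;e^{\mathcal D(x)/2}\le1.
\]
So the set $\{\mathcal D\le2C_6L+2\log2\}$ contributes at least $e^{-C_6L}/2$ to \eqref{affinity}. By the Cauchy--Schwarz inequality, its $\bar p$-probability is at least $e^{-2C_6L}/4$.

Take $C_1=2C_6+1$. One of the sampled points then lies in this set, except with probability $\exp(-e^L/4)$. The reference built from that point has squared distance at most $C(C_6L+1)$ from $\theta^a$, including the appended coordinate. This fixes $C_5$ and proves \eqref{invariant} for $i+1$. A union bound over the at most $e^{2L}$ pairs $(a,i)$ has negligible total probability.

These simulations are efficient. Given any prefix, the conditional law under $q$ is an explicit mixture of products. Propose from it and accept with probability $s/(2T)\ge\epsilon_0/(2T)$. This samples the corresponding conditional law under $\bar p$. Capping every rejection sampler at $e^{CL}$ trials adds a total failure probability of at most $e^{-2L}$.

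\emph{Step 4: proof of (a).} At stage $d$, apply \eqref{fit1} with $A=\bigcup_aB(\theta^a,4L)$. The squared Hellinger error in the truncated model is at most $4\Delta_L(G)+Ce^{-L}$.

Truncating the model and replacing large data vectors each change the law of an observation by at most $Cd\gamma^J$ in total variation. We use $e^{CL}$ observations and $J\ge e^L$. For large $L$, the two experiments can therefore be coupled except with probability $e^{-2L}$. The inequality $(x+y)^2\le\frac54x^2+5y^2$ now gives (a).

\emph{Step 5: proof of (b).} Work in the original model. Let $E$ be the set of pairs $(\theta,y)$ with $\theta$ light and $p_\theta(y)\le e^\ell p_G(y)$. By Jensen's inequality,
\[
\P(E)^2\le\E\{\P(E\mid Y)^2\}
=\iint\sum_y\frac{p_\theta(y)p_{\theta'}(y)}{p_G(y)}\one_E(\theta,y)\one_E(\theta',y)\,dG(\theta)\,dG(\theta').
\]
The inner sum is at most $e^\ell\sum_y\sqrt{p_\theta p_{\theta'}}\le\exp(\ell-c\|\theta-\theta'\|^2)$. The pairs with $\theta$ light and $\theta'\in B(\theta,L)$ have $G\otimes G$-mass at most $e^{-L}$. Hence
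\[
\Delta_L(G)\le\P_G(\imath>\ell)+\big(e^{\ell-L}+e^{\ell-cL}\big)^{1/2}.
\]
Apply (a) with $L=\log d+C\{\ell+\log(1/\epsilon)\}$. \qed

\subsection{Proof of Theorem \ref{thm:regret}}

Suppose that $x=A/B$ lies in $[x_-,x_+]\subset(0,\infty)$ with $B>0$. Let $\hat x$ be $\hat A/\hat B$ clipped to this interval, where $\hat B>0$. Then
\begin{equation}\label{clip}
B|\hat x-x|\le|\hat A-A|+x_+|\hat B-B|.
\end{equation}
Indeed, if $\hat x>x$ then $\hat x\hat B\le\hat A$, so $B(\hat x-x)\le\hat x(B-\hat B)+\hat A-A$. The other case is symmetric. The inequality also holds when $\hat B=0$, for any $\hat x$ in the interval.

Let $\delta_j$ be the Bayes rule and $\hat\delta_j$ our rule. The regret of coordinate $j$ is $\E\{\theta_j^{-\kappa}(\hat\delta_j-\delta_j)^2\}$. Counts $y_j>J_0$ contribute at most $Ce^{-cJ_0}$. The failure event in Theorem \ref{thm:main} contributes at most $C\epsilon$.

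For $\kappa=0$, apply \eqref{clip} to the square root of \eqref{robbins}. With $e=(\sqrt{\hat p}-\sqrt{p_G})^2$, this gives
\[
p_G(y)\{\hat\delta_j(y)-\delta_j(y)\}^2\le C\Big\{e(y)+\frac{a_{y_j}}{a_{y_j+1}}\,e(y+e_j)\Big\}.
\]
Summing over $y$ with $y_j\le J_0$ proves the first bound. This rule does not depend on $J_0$, so we may take $J_0$ of order $\log(2+1/\Delta)$ to obtain the last assertion.

For $\kappa=1$, the approximating polynomial takes values in $[\theta_+^{-1},\theta_-^{-1}]$ on $\Theta$ and is within $Ce^{-cJ_0}$ of $1/\theta_j$. Also $(\hat\delta_j-\delta_j)^2\le C|1/\hat\delta_j-1/\delta_j|$. Applying \eqref{clip} to \eqref{robbins} and summing bounds the remaining regret by $C(J_0)\|\hat p-p_G\|_1+Ce^{-cJ_0}$. Finally, $\|\hat p-p_G\|_1\le H(2+H)$, where $H=H(\hat p,p_G)$. \qed

\subsection{Proofs of Theorems \ref{thm:stat} and \ref{thm:sq}}

For Theorem \ref{thm:stat}, let $\theta^1,\ldots,\theta^{n^3}$ be the draws that define $G'$. A sample from $p_{G'}$ is obtained by choosing $n$ indices with replacement. Choosing them without replacement gives, unconditionally, a sample from $p_G$. The two samples can be coupled to agree except with probability $1/(2n)$. By the triangle inequality,
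\[
\E H^2(p_G,p_{G'})\le2\mathcal R(G)+2\E\mathcal R(G')+1/n.
\]
Let $E=\{y:\max_ap_{\theta^a}(y)>n^4p_G(y)\}$. Then $p_G(E)\le1/n$ and $\E\,p_{G'}(E)\ge\P_G(\imath>4\log n)$. The theorem follows because
\[
H^2(p_G,p_{G'})\ge\big\{\sqrt{p_{G'}(E)}-\sqrt{p_G(E)}\big\}^2\ge p_{G'}(E)/2-p_G(E).
\]

For Theorem \ref{thm:sq}, identify the support with $\{0,1\}$. The success probabilities form an interval $[m_0-b,m_0+b]$ with $b>0$. Let $p_0$ be the product law with all success probabilities equal to $m_0$. Put
\[
\chi(y)=\frac{y-m_0}{\sqrt{m_0(1-m_0)}},\qquad \rho=\frac b{\sqrt{m_0(1-m_0)}}\le1.
\]
For a set $S$ of $r$ coordinates, use success probabilities $m_0+bs_j$ on $S$ and $m_0$ elsewhere, where $(s_j)$ is uniform among sign vectors with product one. The marginal is $p_S=p_0(1+\rho^r\chi_S)$, with $\chi_S=\prod_{j\in S}\chi(y_j)$. Hence $H(p_S,p_0)\ge\frac12\|p_S-p_0\|_1=(2b)^r/2$. With $c=b^2/4$, no output is accurate for both $p_S$ and $p_0$.

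The $\chi_S$ are orthonormal under $p_0$. By Bessel's inequality, a query $\varphi$ has $|\E_{p_S}\varphi-\E_{p_0}\varphi|>\tau$ for at most $\tau^{-2}$ sets $S$. Let the oracle answer $\E_{p_0}\varphi$ whenever this is allowed, and choose $S$ uniformly. A run of $Q$ queries under $p_S$ differs from the run under $p_0$, with the same random choices, with probability at most $Q/\{\tau^2\binom dr\}$. If both runs succeed with probability at least $2/3$, this probability must be at least $1/3$. \qed

\begin{thebibliography}{99}\small
\bibitem{BLMS} T. Banerjee, Q. Liu, G. Mukherjee and W. Sun. A general framework for empirical Bayes estimation in discrete linear exponential family. arXiv:1910.08997, 2019.
\bibitem{BFJKMR} A. Blum, M. Furst, J. Jackson, M. Kearns, Y. Mansour and S. Rudich. Weakly learning DNF and characterizing statistical query learning using Fourier analysis. \emph{STOC}, 1994.
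\bibitem{BGR} L. D. Brown, E. Greenshtein and Y. Ritov. The Poisson compound decision problem revisited. \emph{J. Amer. Statist. Assoc.}, 108:741--749, 2013.
\bibitem{CM} S. Chen and A. Moitra. Beyond the low-degree algorithm: mixtures of subcubes and their applications. \emph{STOC}, 2019.
\bibitem{DK20} I. Diakonikolas and D. M. Kane. Small covers for near-zero sets of polynomials and learning latent variable models. \emph{FOCS}, 2020.
\bibitem{DK24} I. Diakonikolas and D. M. Kane. Implicit high-order moment tensor estimation and learning latent variable models. arXiv:2411.15669, 2024.
\bibitem{DD} T. N. Do and H. Q. Dao. Optimal recovery from moments and polynomial-time density estimation for Gaussian location mixtures. arXiv:2611.36890, 2026.
\bibitem{FOS} J. Feldman, R. O'Donnell and R. A. Servedio. Learning mixtures of product distributions over discrete domains. \emph{SIAM J. Comput.}, 37:1536--1564, 2008.
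\bibitem{GKL} K. Gatmiry, J. Kelner and H. Lee. Learning mixtures of Gaussians using diffusion models. arXiv:2404.18869, 2024.
\bibitem{GJMRS} S. L. Gordon, E. Jahn, B. Mazaheri, Y. Rabani and L. J. Schulman. Identification of mixtures of discrete product distributions in near-optimal sample and time complexity. \emph{COLT}, 2024.
\bibitem{HV} T. S. Han and S. Verd\'u. Approximation theory of output statistics. \emph{IEEE Trans. Inform. Theory}, 39:752--772, 1993.
\bibitem{JO} P. Jain and S. Oh. Learning mixtures of discrete product distributions using spectral decompositions. \emph{COLT}, 2014.
\bibitem{JPTW} S. Jana, Y. Polyanskiy, A. Teh and Y. Wu. Empirical Bayes via ERM and Rademacher complexities: the Poisson model. arXiv:2307.02070, 2023.
\bibitem{JPW} S. Jana, Y. Polyanskiy and Y. Wu. Optimal empirical Bayes estimation for the Poisson model via minimum-distance methods. arXiv:2209.01328, 2022.
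\bibitem{KKLZ} A. Kalavasis, P. K. Kothari, S. Li and M. Zampetakis. Learning mixture models via efficient high-dimensional sparse Fourier transforms. arXiv:2601.05157, 2026.
\bibitem{K98} M. Kearns. Efficient noise-tolerant learning from statistical queries. \emph{J. ACM}, 45:983--1006, 1998.
\bibitem{LL} A. Liu and J. Li. Clustering mixtures with almost optimal separation in polynomial time. \emph{STOC}, 2022.
\bibitem{MOS} E. Mossel, K. Oleszkiewicz and A. Sen. On reverse hypercontractivity. \emph{Geom. Funct. Anal.}, 23:1062--1097, 2013. arXiv:1108.1210.
\bibitem{O11} I. V. Oseledets. Tensor-train decomposition. \emph{SIAM J. Sci. Comput.}, 33:2295--2317, 2011.
\bibitem{PW} Y. Polyanskiy and Y. Wu. Sharp regret bounds for empirical Bayes and compound decision problems. arXiv:2109.03943, 2021.
\bibitem{R56} H. Robbins. An empirical Bayes approach to statistics. \emph{Proc. Third Berkeley Symp.}, 1:157--163, 1956.
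\bibitem{S80} M. Shaked. On mixtures from exponential families. \emph{J. Roy. Statist. Soc. B}, 42:192--198, 1980.
\bibitem{TTV} L. Trevisan, M. Tulsiani and S. Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. \emph{CCC}, 2009.
\end{thebibliography}

\end{document}
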